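\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\X}{\mathbb X}
\newcommand{\D}{\mathbb D}
\newcommand{\OO}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
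\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\sX}{\mathscr X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fP}{\mathfrak P}
\newcommand{\N}{\mathrm N}
\newcommand{\Eis}{\mathrm{Eis}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\mint}{\mathop{\times\mkern-18mu\int}\nolimits}

\begin{document}

\title[Rigid Eisenstein classes and Brumer--Stark units]{Rigid analytic Eisenstein classes for $\SL_n(\Z[1/p])$\\ and Brumer--Stark units}
\author{Claude}
\date{Autonomous unpublished manuscript}

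\begin{abstract}
From the Eisenstein class of a torus bundle we construct, at every level, classes for congruence subgroups of $\SL_n(\Z[1/p])$ with coefficients in the invertible rigid functions on Drinfeld's domain. We prove that their values at totally real points are Brumer--Stark units in ray and ring class fields, after inverting $2$ and an explicit finite set of primes. The lattice attached to the point is arbitrary, and $p$ may be any inert prime, or a ramified prime satisfying a condition that always holds in odd degree. The logarithm of the level one case is the conjecture of Roset and Xu, who proved its trace to $\Q_p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The CM values of Siegel units of varying level generate abelian extensions of imaginary quadratic fields. Darmon and Dasgupta \cite{DD} proposed a $p$-adic substitute over real quadratic fields. Darmon, Pozzi and Vonk \cite{DPV} expressed its level one case through a cocycle for $\SL_2(\Z[1/p])$ with coefficients in rigid analytic functions, and proved that the values of this cocycle are Gross--Stark units. For totally real fields of degree $n$, Roset and Xu \cite{RX} constructed the analogue of the logarithm of this cocycle, restricted to $\SL_n(\Z)$, and computed the local traces of its values.

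In this paper we construct the multiplicative classes themselves, for all $n$ and at all levels, and we identify their values with $p$-units in abelian extensions. Throughout, we fix $n\ge2$, a prime $p$, an embedding $\bar\Q\subset\C_p$, and an integer $c>1$ prime to $p\,(n+1)!$.

\subsection{The log-rigid class and its traces}
Let $\sX_p$ be Drinfeld's domain, the complement of the $\Q_p$-rational hyperplanes in $\mathbb P^{n-1}(\C_p)$. For $p$ sufficiently large, Roset and Xu define a class $J_{E,\mathcal L}$ of degree $n-1$ for $\SL_n(\Z)$ with coefficients in log-rigid functions on $\sX_p$. Let $F$ be a totally real field of degree $n$ in which $p$ is inert, let $\fa$ be an ideal prime to $pc$, and let $\tau\in F^n$ be an oriented basis of $\fa^{-1}$. Let $u$ be the $c$-smoothed Gross--Stark unit of the narrow Hilbert class field of $F$.

\begin{theorem}[{\cite[Theorem 1.5]{RX}}]\label{thm:RX}
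We have $\Tr_{F_p/\Q_p}J_{E,\mathcal L}[\tau]=\Tr_{F_p/\Q_p}\log_p(u^{\sigma_\fa})$.
\end{theorem}

They conjecture that the traces can be removed \cite[Conjecture 1.6]{RX}, and prove this when $F/\Q$ is Galois and $\fa$ is Galois stable. Even the conjecture gives limited information. The logarithm forgets valuations and roots of unity, no extension ramified at a finite prime appears, and the unit $u$ is trivial for odd $n$. Accordingly, \cite[Remark 1.8]{RX} asks for a theory with arbitrary bases $\tau$ and higher level.

\subsection{Construction of the rigid classes}
A \emph{level function} is a map $f\colon(\Z/N\Z)^n\to\Z$, with $N$ prime to $pc$, such that $f(px)=f(x)$. Let $\Gamma_f$ be its stabilizer in $\SL_n(\Z[1/p])$, and let $\cA$ be the ring of rigid analytic functions on $\sX_p$ defined over $\Q_p$. We construct canonical classes
\[
\cJ_f\in H^{n-1}(\Gamma_f,\cA^\times)\ \text{ if } f(0)=0,\qquad
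\cJ_f\in H^{n-1}(\Gamma_f,\cA^\times/p^\Z)\ \text{ in general}.
\]
No prime is inverted in the coefficients and $p$ is arbitrary. For $N=1$ and $f=1$ we get a class $\cJ_1$ for the full group $\SL_n(\Z[1/p])$, and $\log_p\cJ_1$ restricts to $J_{E,\mathcal L}$.

\subsection{Values at totally real points}\label{ss:values}
Let $F$ be a totally real field of degree $n$, and let $\tau\in F^n$ be any $\Q$-basis of $F$. It defines a point of $\sX_p$ exactly when $F$ has a single prime $\fp$ above $p$. Assume this and write $p\cO_F=\fp^e$. We identify $\Q^n$ with $F$ by $x\mapsto\tau^tx$, and $\Z^n$ with a lattice $\Lambda\subset F$. Let $F_+^\times$ be the group of totally positive elements. The group $U=\Gamma_f\cap F_+^\times$ has finite index in the group $U_F$ of totally positive units, so $U\simeq\Z^{n-1}$. Restricting $\cJ_f$ to $U$, evaluating at $\tau$, and pairing with the fundamental class gives
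\[
\cJ_f[\tau]\in F_\fp^\times\qquad(\text{modulo $p^\Z$ if } f(0)\ne0).
\]

We now describe the corresponding class field and unit. Let $\A_F^\fp$ be the finite adeles away from $\fp$, and let $\hat\Lambda\subset\A_F^\fp$ be the closure of $\Lambda$. View $f$ as a function on $\hat\Lambda/N\hat\Lambda=c^{-1}\hat\Lambda/Nc^{-1}\hat\Lambda$, and put
\[
f_c=f\cdot(1_{c^{-1}\hat\Lambda}-c^n1_{\hat\Lambda}).
\]
Write $\sigma_t$ for the Artin symbol of an idele $t$. Let $K\subset(\A_F^\fp)^\times$ be the stabilizer of $(\hat\Lambda,f)$. Let $H$ be the largest abelian extension of $F$ that is fixed by $\sigma_t$ for all $t\in K$ and in which $\fp$ splits completely. Thus $H\subset F_\fp$. Let $\cU_H$ be the group of elements of $H$ with absolute value $1$ at all places, finite or infinite, that do not lie above $\fp$. The \emph{Brumer--Stark unit} $u_{f,\tau}\in\cU_H\otimes\Q$ is determined by
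\begin{equation}\label{eq:defu}
\ord_\fp(\sigma_tu_{f,\tau})=\sum_{j=0}^{e-1}\ \sum_{\substack{x\in F_+^\times/U\\ \ord_\fp x\ge j}}f_c(tx)\,\N x^{-s}\Big|_{s=0}\qquad\text{for all } t\in(\A_F^\fp)^\times .
\end{equation}
For example, if $f=1$ and $p$ is inert, then $H$ is the narrow ring class field of the order of $\Lambda$, made maximal at $p$. If $\Lambda$ is an ideal and $f$ is the characteristic function of $p^\Z v$, where $v\in\Lambda/N\Lambda$ has annihilator $\fm$, then $H$ is the decomposition field of $\fp$ in the narrow ray class field modulo $\fm$.

Call a prime $\ell$ \emph{good} for $H$ if $H\cap F(\mu_{\ell^\infty})$ is totally real. Let $m$ be the product of $2$ and the finitely many odd primes that are not good.

\begin{theorem}\label{thm:main}
Suppose that $p$ is good for $H$. This holds whenever $e$ is odd, and so whenever $p$ is inert or $n$ is odd. Then $u_{f,\tau}\in\cU_H\otimes\Z[1/m]$, and
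\[
\cJ_f[\tau]=u_{f,\tau}\qquad\text{in } F_\fp^\times\otimes\Z[1/m].
\]
If $f(0)\neq0$, the equality is in $(F_\fp^\times/p^\Z)\otimes\Z[1/m]$.
\end{theorem}

In particular the values are algebraic. By \eqref{eq:defu}, the theorem includes a Shimura reciprocity law in the same groups: if $\tau'$ is a basis of a lattice with closure $t^{-1}\hat\Lambda$ and $f'(x)=f(tx)$, then $\sigma_t\cJ_f[\tau]=\cJ_{f'}[\tau']$. The assumption of a single prime above $p$ serves only to produce a point of $\sX_p$. Theorem~\ref{thm:general} gives the underlying formula with no condition on the splitting of $p$.

\begin{corollary}\label{cor:RX}
Let $p$ be inert in $F$ and let $\tau$, $\fa$, $u$ be as in Theorem~\ref{thm:RX}. Then $\cJ_1[\tau]=u^{\sigma_\fa}$ in $(F_p^\times/p^\Z)\otimes\Z[1/m]$, and an odd prime $\ell$ divides $m$ only if $\ell\cO_F$ is the square of an ideal. In particular, \cite[Conjecture 1.6]{RX} holds.
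\end{corollary}

By varying the level we obtain class fields from a single point $\tau$.

\begin{corollary}\label{cor:CFT}
Let $p$ be inert in $F$ and let $\tau$ be a basis of $\cO_F$. Every CM field that is cyclic over $F$, and in which $p\cO_F$ splits completely, equals $F(\cJ_f[\tau]^k)$ for suitable $c$ and $f$ and all sufficiently divisible $k$. Let $\alpha_i\in F$ be negative exactly at the $i$th real place. Then the fields obtained from any two inert primes, together with $\sqrt{\alpha_1},\dots,\sqrt{\alpha_n}$, generate $F^{\mathrm{ab}}$.
\end{corollary}

\begin{remark}
One would like Theorem~\ref{thm:main} with $m=1$ and with no hypothesis on $p$. We do not prove this. When $e$ is even and $p$ is not good, Proposition~\ref{prop:bad} shows that the formula in $F_\fp^\times\otimes\Q$ can fail only in the components of the finitely many characters of $\Gal(F(\mu_{p^\infty})/F)$ that are trivial on the decomposition group of $\fp$.
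\end{remark}

\subsection{Related work}
For $n=2$, the logarithmic form of Corollary~\ref{cor:RX} is the theorem of \cite{DPV}, and ring and ray class invariants were introduced in \cite{DD} and \cite{Cha}. For general $F$, the closest result is due to Dasgupta and Kakde \cite[Theorem 1.6]{DK2}. For odd $p$, and under the same hypothesis on $H\cap F(\mu_{p^\infty})$, they prove Dasgupta's formula \cite{Das} for Brumer--Stark units up to a root of unity. That root of unity is the subject of \cite{Hon}, and \cite{DHS} shows that the formula agrees with the cohomological one of Dasgupta and Spie\ss\ \cite{DS}. These formulas are built from Shintani cones in $F$. We use neither them nor a comparison of topological and Shintani classes such as \cite{Bez}. The constructions of $F^{\mathrm{ab}}$ in \cite{DK2} and \cite{RX2} apply to every totally real field and use infinitely many primes $p$.

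Our Eisenstein class refines the one of Bergeron, Charollois and Garc\'ia \cite{BCG}. Passing to a limit over lattices follows Beilinson, Kings and Levin \cite{BKL} and Galanakis and Spie\ss\ \cite{GS}. A different construction of rigid classes for $\SL_n(\Z[1/p])$, by symbol complexes, is announced in \cite{RX}.

The strategy of the proof comes from \cite{Das} and \cite{DK2}: show that both sides satisfy Gross's tower of fields congruence \cite{Gro}, and let auxiliary primes vary. For Brumer--Stark units in CM extensions the congruence is known \cite{DK2,BBDS,DKS}. We include a short proof of the case we need, so that our only deep arithmetic input is the Brumer--Stark theorem \cite{DK1,DKSW}. This proof is modelled on the Kolyvagin--Rubin congruence for Euler systems \cite[Chapter IV]{Rub}. It shares with \cite{BBDS} the use of an auxiliary extension in which Frobenius has large order.

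\subsection{Structure of the paper}
Section~\ref{s:eis} constructs an integral Eisenstein class for $\GL_n(\Z_{(c)})$, and Section~\ref{s:rigid} derives the classes $\cJ_f$ from it. Sections~\ref{s:values} and~\ref{s:units} compute the norm residue symbols of the values and of the Brumer--Stark units. Section~\ref{s:proof} compares the two and proves the results above.

\section{The integral Eisenstein class}\label{s:eis}

In this section we assemble the Eisenstein classes of all tori isogenous to $\R^n/\Z^n$ by an isogeny of degree prime to $c$. We then pull back to torsion points and descend modulo the scalar $p$.

Let $\Z_{(c)}$ be the ring of rationals with denominator prime to $c$. Put $W=\Z_{(c)}^n$ and $\cG=\GL_n(\Z_{(c)})$, and let $\Z_\epsilon$ be $\Z$ with $\cG$ acting by the sign of the determinant. For a chain complex of $\cG$-modules, $\Ext_\cG^j(-,\Z_\epsilon)$ means hyper-Ext. For a $\Z$-free module $M$ it equals $H^j(\cG,\Hom(M,\Z_\epsilon))$. We write $C_*$ for normalized singular chains.

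\subsection{A limit of tori}
Consider the lattices $L\subset W$ with $\Z_{(c)}L=W$, and put $T_L=\R^n/L$. The $c$-torsion $T_L[c]$ is identified with $Q=c^{-1}W/W$ for every $L$. Let $\tilde T_L$ be the real oriented blow-up of $T_L$ along $T_L[c]$. It replaces each $c$-torsion point by the sphere $S^{n-1}=(\R^n-0)/\R_{>0}$, and is homotopy equivalent to $T_L-T_L[c]$.

For $L'\subset L$ there is a transfer $C_*(\tilde T_L)\to C_*(\tilde T_{L'})$: take the sum of all lifts of a simplex to the covering $\tilde T_L\times_{T_L}T_{L'}$, and collapse the spheres that do not lie over $T_{L'}[c]$. These maps are transitive and compatible with the usual transfers for the tori $T_L$. We obtain a map of complexes of $\cG$-modules
\[
\tilde\cT=\varinjlim_L C_*(\tilde T_L)\longrightarrow\cT=\varinjlim_L C_*(T_L).
\]
By excision, its cone has homology $\Z[Q]\otimes\Z_\epsilon$, concentrated in degree $n$. This gives an exact sequence
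\begin{equation}\label{eq:res}
\Ext^{n-1}_\cG(\cT,\Z_\epsilon)\to\Ext^{n-1}_\cG(\tilde\cT,\Z_\epsilon)\xrightarrow{\ \mathrm{res}\ }\Hom_\cG(\Z[Q],\Z)\to\Ext^{n}_\cG(\cT,\Z_\epsilon).
\end{equation}

\begin{proposition}\label{prop:class}
There is a unique class $\mathbf z\in\Ext^{n-1}_\cG(\tilde\cT,\Z_\epsilon)$ with residue $1_Q-c^n1_{\{0\}}$.
\end{proposition}

\begin{proof}
Let $a$ be a positive integer prime to $c$. The scalar $a^{-1}\in\cG$ acts on $\cT$ through the transfer of multiplication by $a$ on each $T_L$. Hence it acts on $H_i(\cT)$ by $a^{n-i}$. It is central and acts trivially on $\Z_\epsilon$, so $a^{n-i}-1$ kills $\Ext^j_\cG(H_i(\cT),\Z_\epsilon)$ for all $j$.

For fixed $0\le i<n$, the integers $a^{n-i}-1$ have no common prime factor $\ell$. Indeed, if $\ell\nmid c$ take $a=\ell$. If $\ell\mid c$, then $\ell-1>n$, and we take a primitive root modulo $\ell$. So only $H_n(\cT)=\Z_\epsilon$ contributes, and $\Ext^j_\cG(\cT,\Z_\epsilon)=H^{j-n}(\cG,\Z)$. The first term of \eqref{eq:res} is therefore $0$ and the last is $\Z$. The last map sends a function on $Q$ to the sum of its values, because the fundamental class of a torus maps to the sum of the local classes. This sum vanishes for $1_Q-c^n1_{\{0\}}$.
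\end{proof}

Let $T=T_{\Z^n}$. Pulling $\mathbf z$ back to $C_*(\tilde T_{\Z^n})$ gives a class $z$ in the $\SL_n(\Z)$-equivariant cohomology of $T-T[c]$.

\begin{lemma}\label{lem:BCG}
Over a torsion-free congruence subgroup of $\SL_n(\Z)$, and with coefficients in $\Z[1/c]$, the class $z$ is the Eisenstein class of \cite{BCG}.
\end{lemma}

\begin{proof}
That class is the unique one which has residue $T[c]-c^n\{0\}$ and is invariant under the pushforwards $[a]_*$ for $a$ prime to $c$; see \cite[Theorem 2.4]{RX}. The class $z$ has this residue. The operator $[a]_*$ is induced by the action of $a^{-1}$ on $\tilde\cT$, which fixes $\mathbf z$.
\end{proof}

\subsection{Pullback to torsion points}
Write $\cS(X)$ for the group of locally constant, compactly supported functions $X\to\Z$, and $\cS^0(X)$ for those vanishing at $0$. For the spaces used here these are free abelian groups. Let $\A^c$ be the finite adeles of $\Q$ away from $c$, and put
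\[
\cS=\cS((\A^c)^n)=\varinjlim_L\Z[W/L],\qquad \cS^0=\cS^0((\A^c)^n).
\]
The sphere over $0$ and the nonzero points of $W/L$ span a subcomplex of $C_*(\tilde T_L)$. Transfer preserves these subcomplexes. Their limit is the fibre product
\[
\tilde\cS=\cS\times_\Z C_*(S^{n-1}),
\]
formed with evaluation at $0$ and the augmentation. It contains $\cS^0$ in degree zero.

\begin{definition}
Let $\Eis\in H^{n-1}(\cG,\Hom(\cS^0,\Z_\epsilon))$ be the pullback of $\mathbf z$ along $\cS^0\subset\tilde\cS\to\tilde\cT$.
\end{definition}

Evaluating at $\phi\in\cS^0$ gives a class $\Eis(\phi)$ for the stabilizer of $\phi$. It is unchanged when $\phi$ is dilated by a positive scalar in $\cG$. If $\phi$ is the characteristic function of a nonzero point $v\in W/\Z^n$, then $\Eis(\phi)=v^*z$ on the stabilizer of $v$ in $\SL_n(\Z)$.

\begin{lemma}\label{lem:free}
Let $V=\Q_p^n$ and $\pi=p$, or let $V$ be a $p$-adic field and $\pi\ne0$ an element of positive valuation. Put $Z=\pi^\Z$. For every $Z$-module $X$ that is free over $\Z$, the module $\cS(V)\otimes X$ is free over $\Z[Z]$.
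\end{lemma}

\begin{proof}
It suffices to treat $X=\Z$. Let $B$ be $\Z_p^n$ or the valuation ring. Complete $1_{B-\pi B}$ to a basis of $\cS(B-\pi B)$. This is a $\Z[Z]$-basis of $\cS^0(V)$. Since $\cS(V)=\cS^0(V)\oplus\Z1_B$ and $1_{B-\pi B}=(1-\pi)1_B$, replacing $1_{B-\pi B}$ by $1_B$ gives a basis of $\cS(V)$.
\end{proof}

Now take $Z=p^\Z\subset\cG$. Let $\cS_Z$ be the coinvariants, and let $\cM\subset\cS_Z$ be the kernel of evaluation at $0$. Both are $\Z$-free by Lemma~\ref{lem:free}.

\begin{proposition}\label{prop:descent}
There is a canonical class $\mathbf E\in H^{n-1}(\cG/Z,\Hom(\cM,\Z_\epsilon))$ whose pullback along $\cG\to\cG/Z$ and $\cS^0\to\cM$ is $\Eis$.
\end{proposition}

\begin{proof}
The kernel of $\tilde\cS\to\cS$ is the reduced chain complex of $S^{n-1}$, whose homology is $\Z_\epsilon$ in degree $n-1$. Hence there is an exact sequence
\[
0\to\Ext_\cG^{n-1}(\cS,\Z_\epsilon)\to\Ext_\cG^{n-1}(\tilde\cS,\Z_\epsilon)\to\Z\to\Ext_\cG^{n}(\cS,\Z_\epsilon).
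\]
As $Z$ acts trivially on $S^{n-1}$, there is a similar sequence for $\cG/Z$, $\cS_Z$ and $\tilde\cS'=\cS_Z\times_\Z C_*(S^{n-1})$. Because $\cS$ is free over $\Z[Z]$, inflation identifies $\Ext^j_{\cG/Z}(\cS_Z,\Z_\epsilon)$ with $\Ext^j_\cG(\cS,\Z_\epsilon)$ for all $j$. By the five lemma, the pullback of $\mathbf z$ to $\tilde\cS$ comes from a unique element of $\Ext^{n-1}_{\cG/Z}(\tilde\cS',\Z_\epsilon)$. Let $\mathbf E$ be its restriction to $\cM\subset\tilde\cS'$.
\end{proof}

\section{Drinfeld's domain and the rigid classes}\label{s:rigid}

In this section we turn $\mathbf E$ into classes with coefficients in rigid functions. The tool is a multiplicative Poisson transform, of the kind used in \cite{DD,DPV}.

\subsection{The multiplicative lift}
Let $\D=\Hom(\cS(\Q_p^n)_Z,\Z)$ be the group of $\Z$-valued distributions on $\Q_p^n$ that are invariant under multiplication by $p$. Put $\X=\Z_p^n-p\Z_p^n$, so that $\nu(\X)=0$ for $\nu\in\D$. By the proof of Lemma~\ref{lem:free}, restriction identifies $\D/\Z\delta_0$ with the group $\D_0(\X,\Z)$ of measures of total mass zero on $\X$. For $\nu\in\D$ and $z\in\sX_p$, define
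\[
P(\nu)(z)=p^{\nu(\Z_p^n)}\mint_\X z^tx\ d\nu(x),
\]
where the multiplicative integral is the limit of Riemann products.

\begin{lemma}\label{lem:poisson}
This defines a $\GL_n(\Q_p)$-equivariant homomorphism $P\colon\D\to\cA^\times$ with $P(\delta_0)=p$.
\end{lemma}

\begin{proof}
Since $\nu(\X)=0$, the Riemann products are homogeneous of degree zero in $z$, and so lie in $\cA^\times$. The domain $\sX_p$ is exhausted by the affinoids on which $\ord_p(z^tx)\le k$ for all $x\in\X$, with $z$ unimodular. On such an affinoid, $x\equiv x'\bmod p^r$ implies $z^tx/z^tx'\equiv1\bmod p^{r-k}$. Hence the Riemann products and their inverses converge uniformly, and $P(\nu)\in\cA^\times$.

If $h\in\cS^0(\Q_p^n)$, the invariance of $\nu$ gives $\mint(z^tx)^{h(x)-h(x/p)}d\nu=p^{-\nu(h)}$. Therefore
\begin{equation}\label{eq:anyB}
P(\nu)(z)=p^{\nu(B)}\mint(z^tx)^{1_B(x)-1_{pB}(x)}\,d\nu(x)
\end{equation}
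for every compact open neighbourhood $B$ of $0$. Replacing $B$ by $\gamma B$ shows that $P(\gamma\nu)(z)=P(\nu)(\gamma^tz)$, which is the equivariance.
\end{proof}

\subsection{The classes $\cJ_f$}
Extend a level function $f$ by zero from $\prod_{\ell\nmid pc}\Z_\ell^n$ to $(\A^{pc})^n$. The map $h\mapsto h\otimes f$ from $\cS(\Q_p^n)$ to $\cS$ commutes with $\Gamma_f$ and $Z$. It induces a $\Gamma_f$-equivariant map $\Hom(\cM,\Z)\to\D/\Z\delta_0$, which lifts naturally to $\D$ if $f(0)=0$.

\begin{definition}
Let $\cJ_f$ be the image of $\mathbf E|_{\Gamma_f}$ under this map followed by $P$. It has coefficients in $\cA^\times$ if $f(0)=0$, and in $\cA^\times/p^\Z$ in general.
\end{definition}

\begin{proposition}\label{prop:compare}
Whenever $J_{E,\mathcal L}$ is defined, it equals the restriction of $\log_p\cJ_1$ to $\SL_n(\Z)$.
\end{proposition}

\begin{proof}
On $\D_0(\X,\Z)$, the map $\log_p\circ P$ is the map $\mathrm{ST}$ of \cite{RX}, and $J_{E,\mathcal L}=\mathrm{ST}(\mu_0)$. The rational class $\mu_0$ is characterized by two properties \cite[\S\S4.2, 4.4]{RX}. It lies in the $(-1)$-eigenspace for $\GL_n(\Z)/\SL_n(\Z)$. For each $r\ge1$, its value on $(1,0,\dots,0)^t+p^r\Z_p^n$ is the pullback of the Eisenstein class by $v_r=(p^{-r},0,\dots,0)^t$. The image of $\mathbf E$ has the first property because it extends to $\GL_n(\Z)$ with the twist $\Z_\epsilon$. It has the second by Lemma~\ref{lem:BCG} and the invariance of $\Eis$ under dilation by $p^r$.
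\end{proof}

\section{Values at totally real fields}\label{s:values}

In this section we restrict the Eisenstein class to a totally real field, and express the norm residue symbols of the resulting values through partial zeta values. We allow any splitting of $p$.

\subsection{Definition and first properties}\label{ss:setup}
Let $F$ be totally real of degree $n$, identified with $\Q^n$ by a basis $\tau$ of a lattice $\Lambda$. Put $\cC=F^\times\cap\cG$; this is the stabilizer in $F^\times$ of $\Lambda_c=\prod_{\ell\mid c}\Lambda\otimes\Z_\ell$. Let $\fp$ be the prime given by $F\subset\C_p$. Choose a totally positive $\pi\in\cC$ with $(\pi)=\fp^e$ for some $e\ge1$, taking $\pi=p$ if $\fp$ is the only prime above $p$. From now on
\[
Z=\pi^\Z,\qquad\OO=\cO_\fp-\pi\cO_\fp .
\]
Fix a subgroup $U\subset U_F\cap\cC$ of finite index. We order the real places so that $\tau$ is positively oriented, and orient the fundamental class $[U]\in H_{n-1}(U,\Z)$ as in \cite[\S6.2]{RX}.

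The Artin map sends uniformizers $\varpi_\fq$ to arithmetic Frobenius elements $\sigma_\fq$. Let $\iota$ be complex conjugation at the first real place. A \emph{character} is a continuous homomorphism $\psi\colon\Gal(F^{\mathrm{ab}}/F)\to\Q/\Z$, with local components $\psi_v\colon F_v^\times\to\Q/\Z$. Ramification refers only to finite places. For a function $g$ on adeles and an idele $t$, we write $g^t(x)=g(tx)$.

Let $\cN=\cS(F_\fp)\otimes\cS^0(\A_F^{\fp c})\subset\cS^0$. By Lemma~\ref{lem:free}, the restriction of $\Eis$ to $\cC$ and $\cN$ is inflated from a unique class in $H^{n-1}(\cC/Z,\Hom(\cN_Z,\Z_\epsilon))$. Its cap product with $[U]$ lies in $\Hom(\cN_Z,\Z)_U$. Choose a representative $\lambda\colon\cN_Z\to\Z$. Since $\cC$ is abelian and inner automorphisms act trivially on cohomology,
\begin{equation}\label{eq:sign}
\alpha\lambda=\sign(\N\alpha)\,\lambda\quad\text{in }\Hom(\cN_Z,\Z)_U\qquad(\alpha\in\cC).
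\end{equation}

\begin{definition}
Let $\cF$ be the group of $UZ$-invariant elements of $\cS^0(\A_F^{\fp c})$. For $g\in\cF$, let $\lambda_g$ be the $Z$-invariant distribution $h\mapsto\lambda(h\otimes g)$ on $F_\fp$, and put
\[
J(g)=\pi^{\lambda_g(\cO_\fp)}\mint_\OO x\ d\lambda_g(x)\in F_\fp^\times .
\]
\end{definition}

The argument for \eqref{eq:anyB}, together with $\lambda_g(\OO)=0$, shows that this expression is unchanged when $\lambda_g$ is translated by an element of $F_\fp^\times$. Thus $J$ is a homomorphism independent of the representative $\lambda$. In the setting of \S\ref{ss:values} we may take $\lambda$ to be the restriction of a representative of $\mathbf E\frown[U]$. Then \eqref{eq:anyB} with $B=\cO_\fp$ gives
\begin{equation}\label{eq:JJ}
\cJ_f[\tau]=J(f)\qquad\text{if } f(0)=0.
\end{equation}

Let $K\subset(\A_F^\fp)^\times$ be a compact open subgroup that preserves $\Lambda_c$, and let $H$ be the class field of $F_\fp^\times K$, as in \S\ref{ss:values}.

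\begin{lemma}\label{lem:sign}
Let $g\in\cF^K$ and $t\in(\A_F^{\fp c})^\times$.
\begin{enumerate}
\item The value $J(g^t)$ depends only on $g$ and $\sigma_t|_H$. If $\sigma_t|_H=\iota$, then $J(g^t)=J(g)^{-1}$.
\item In the setting of \S\ref{ss:values}, if $\sigma_t|_H=\iota$, then $J(f-f^t)=\cJ_f[\tau]^2$ modulo $p^\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\sigma_t|_H=\iota^i$ with $i\in\{0,1\}$. By class field theory, $t=\alpha\kappa$ in $(\A_F^\fp)^\times$, where $\kappa\in K$, $\alpha\in F^\times$ and $\sign(\N\alpha)=(-1)^i$. The components at $c$ show that $\alpha\in\cC$. As $g^t=g^\alpha$, equation \eqref{eq:sign} gives $J(g^t)=J(g)^{(-1)^i}$. Applied to all translates of $g$, this proves (1). For (2), use the same argument with $\mathbf E\frown[U]\in\Hom(\cM,\Z)_U$, which also satisfies \eqref{eq:sign}.
\end{proof}

\subsection{Periods and zeta values}
For a $U$-invariant test function $\Phi$ on the finite adeles of $F$, put
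\[
\zeta(\Phi)=\sum_{x\in F_+^\times/U}\Phi(x)\,\N x^{-s}\Big|_{s=0}.
\]
For a function $\phi$ on adeles away from $c$, put $\phi_c=\phi\otimes(1_{c^{-1}\Lambda_c}-c^n1_{\Lambda_c})$.

We use the following period formula from \cite[\S12]{BCG}. Let $v\in W/\Lambda$ be nonzero. Suppose that $U$ lies in a torsion-free congruence subgroup of $\SL_n(\Z)$ that fixes $v$. Then
\begin{equation}\label{eq:period}
\langle v^*z,[U]\rangle=\frac1{2^n}\sum_{x\in F^\times/U}\bigl(1_{v+c^{-1}\Lambda}-c^n1_{v+\Lambda}\bigr)(x)\,\frac{\sign(\N x)}{|\N x|^s}\bigg|_{s=0}.
\end{equation}
The computation is reproduced in the proof of \cite[Theorem 6.8]{RX}. It is written there for ideals and $p$-power torsion, but the unfolding uses only that the two cosets are $U$-stable.

\begin{proposition}\label{prop:period}
If $\phi\in\cN$ is $U$-invariant, then $\lambda(\phi)=\zeta(\phi_c)$.
\end{proposition}

\begin{proof}
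We show that $\langle\Eis(\phi),[U]\rangle=\zeta(\phi_c)$ for all $U$-invariant $\phi\in\cS^0$. Both sides are linear in $\phi$ and invariant under positive dilations. Shrinking $U$ multiplies both by the index. So we may assume that $\phi$ is the characteristic function of a point $v$ as in \eqref{eq:period}. Write the characteristic function of $F_+^\times$ as $2^{-n}\sum_\varepsilon\varepsilon$, summed over the sign characters of $F^\times$. The term $\varepsilon=\sign\circ\N$ gives \eqref{eq:period}. The other terms are combinations of $L$-values at $0$ of finite order characters that are not totally odd. These vanish because $n\ge2$.
\end{proof}

\subsection{Norm residue symbols of the values}\label{ss:I}
Let $R$ be a finite set of primes not dividing $\fp c$, and let $\psi$ be a character unramified outside $R\cup\{\fp\}$. Put
\[
\psi_R(x)=\sum_{v\in R}\psi_v(x_v),\qquad\psi_*(x)=\psi_\fp(x_\fp)+\psi_R(x).
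\]
By Artin reciprocity, $\psi_*$ vanishes on $U_FZ$. Call a function \emph{$R$-primitive} if it vanishes unless $x_v\in\cO_v^\times$ for all $v\in R$. For an $R$-primitive and $U$-invariant $G\in\cS(\A_F^\fp)$, define
\[
I_\psi(G)=\sum_{a\in\Q/\Z}\zeta\bigl((1_\OO\otimes G)\,1_{\psi_*=a}\bigr)\,a\ \in\Q/\Z,
\]
provided that the zeta values in this finite sum are integers.

\begin{proposition}\label{prop:an}
If $g\in\cF$ is $R$-primitive, then $I_\psi(g_c)$ is defined and $\psi_\fp(J(g))=I_\psi(g_c)$.
\end{proposition}

\begin{proof}
Extend $\lambda$ linearly to $\cN\otimes\Q/\Z$. By Proposition~\ref{prop:period}, the zeta values are integers and
\[
I_\psi(g_c)=\lambda(1_\OO\psi_\fp\otimes g)+\lambda(1_{\cO_\fp}\otimes g\psi_R)-\lambda(1_{\pi\cO_\fp}\otimes g\psi_R).
\]
The first term is $\psi_\fp(\mint_\OO x\,d\lambda_g)$. Substituting $\pi x$ for $x$ in the third term shows that the last two terms add up to $-\psi_R(\pi)\lambda_g(\cO_\fp)=\psi_\fp(\pi)\lambda_g(\cO_\fp)$.
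\end{proof}

\section{Brumer--Stark units and their norm residue symbols}\label{s:units}

In this section we prove the counterpart of Proposition~\ref{prop:an} for Brumer--Stark units. Here $H$ denotes any finite abelian extension of $F$ in which $\fp$ splits completely.

\subsection{The Brumer--Stark theorem}
Fix a prime $\ft\ne\fp$ of $F$ with residue characteristic greater than $n+1$. Let $L/F$ be a finite abelian extension, unramified outside a finite set $S$ of primes with $\ft\notin S$. The only root of unity in $L$ congruent to $1$ modulo $\ft$ is $1$. With $\zeta_S(\sigma,s)$ the partial zeta function that omits the primes in $S$, put
\[
\Theta_{L,S}=(1-\N\ft\,\sigma_\ft^{-1})\sum_{\sigma\in\Gal(L/F)}\zeta_S(\sigma,0)\sigma^{-1}=\sum_\sigma z_{L,S}(\sigma)\sigma^{-1}.
\]
The coefficients $z_{L,S}(\sigma)$ are integers \cite{DR}. These elements are compatible with restriction to subfields, and adding a prime $\fq$ to $S$ multiplies them by $1-\sigma_\fq^{-1}$. Since $n\ge2$, every complex conjugation acts on them by $-1$.

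\begin{theorem}[{\cite{DK1}, \cite[Theorem 1.1]{DKSW}}]\label{thm:BS}
Let $L$ be a CM field, and let $\mathfrak Q$ lie above a prime of $F$ outside $S\cup\{\ft\}$ that splits completely in $L$. Then $\mathfrak Q^{\Theta_{L,S}}$ has a generator that is congruent to $1$ modulo $\ft$ and has absolute value $1$ at all infinite places.
\end{theorem}

Put $\theta_{L,S}=2^{n-1}\Theta_{L,S}$. For every $L$, and every fractional ideal $\fA$ of $L$ prime to $\ft$, the ideal $\fA^{\theta_{L,S}}$ has a unique generator $\beta_{L,S}(\fA)$ with these two properties. Indeed,
\begin{equation}\label{eq:principal}
\beta_{L,S}((a))=a^{\theta_{L,S}}\qquad\text{for } a\equiv1\bmod\ft,
\end{equation}
and every ray class modulo $\ft$ contains a prime $\mathfrak Q$ as in the theorem. So for CM fields a generator exists even without the factor $2^{n-1}$. In general, the products of two complex conjugations generate a group $C$, of order dividing $2^{n-1}$, which fixes $\Theta_{L,S}$. Thus $\fA^{|C|\Theta_{L,S}}$ is extended from $(\N_{L/L^C}\fA)^{\Theta_{L^C,S}}$. Either $L^C$ is a CM field, or it is totally real and $\Theta_{L^C,S}=0$.

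By uniqueness, $\beta_{L,S}$ is multiplicative and Galois equivariant. It commutes with norms to subfields, and adding $\fq$ to $S$ raises it to the power $1-\sigma_\fq^{-1}$. We write $\fP_L$ for the prime of $L$ given by $L\subset\C_p$.

\subsection{Gross's congruence}
We recall Dwork's description of the local Artin map; see \cite[Chapter XIII, \S5]{Ser} and \cite{Haz}. Let $\mathcal L/F_\fp$ be totally ramified and abelian, with group $\Gamma$. Let $\breve{\mathcal L}$ and $\breve F_\fp$ be the completed maximal unramified extensions, and let $\varphi$ be the Frobenius of $\breve{\mathcal L}/\mathcal L$. Let $V$ be the group generated by the elements $y^{\gamma-1}$ with $y\in\cO_{\breve{\mathcal L}}^\times$ and $\gamma\in\Gamma$. There is an exact sequence
\begin{equation}\label{eq:dwork}
1\to\Gamma\xrightarrow{\ i\ }\cO_{\breve{\mathcal L}}^\times/V\xrightarrow{\ \N_\Gamma\ }\cO_{\breve F_\fp}^\times\to1,
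\end{equation}
where $b^{\gamma-1}\equiv i(\gamma)^{\ord b}\bmod V$ for all $b\in\mathcal L^\times$. Dwork's theorem says the following. If $Y$ is a unit with $\N_\Gamma Y\in F_\fp$ and $Y^{\varphi-1}\equiv i(s)\bmod V$, then the Artin symbol of $\N_\Gamma Y$ in $\Gamma$ is $s^{-1}$.

\begin{proposition}\label{prop:gross}
Let $H$ be unramified outside $S$, where $\fp,\ft\notin S$. Let $\psi$ be a character unramified outside $S'=S\cup\{\fp\}$. Suppose that there is a character $\xi$, unramified outside $S$, with $\psi_\fp(F_\fp^\times)\subset\xi_\fp(F_\fp^\times)$. Then for every $\sigma\in\Gal(H/F)$,
\begin{equation}\label{eq:gross}
2\,\psi_\fp\bigl(\sigma\beta_{H,S}(\fP_H)\bigr)=-2^n\sum_{\substack{\rho\in\Gal(L/F)\\ \rho|_H=\sigma}}z_{L,S'}(\rho)\,\psi(\rho).
\end{equation}
Here $L\supset H$ is any finite abelian extension of $F$, unramified outside $S'$, through which $\psi$ factors.
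\end{proposition}

\begin{proof}
\emph{Reductions.} Both sides are additive in $\psi$ and independent of $L$. If $\psi$ is unramified at $\fp$, we can take $L$ unramified at $\fp$. Then $z_{L,S'}(\rho)=z_{L,S}(\rho)-z_{L,S}(\rho\sigma_\fp^{-1})$, and both sides equal $2^nz_{H,S}(\sigma)\psi(\sigma_\fp)$. Subtracting a multiple of $\xi$, we may therefore assume that $\psi_\fp(\varpi_\fp)=0$.

Let $L'$ be the compositum of $H$ and the fields cut out by $\psi$ and $\xi$. The pair $(\psi,\xi)$ is injective on the decomposition group of $\fp$ in $L'/F$. So this group is $\Gamma\times\langle\varphi\rangle$, where $\Gamma$ is the inertia group and $\varphi$ is the Artin symbol of $\varpi_\fp$. By hypothesis, the order $k$ of $\varphi$ kills $\Gamma$. Formula \eqref{eq:gross} for the decomposition field implies it for $H$, by taking norms. So we may assume that $\Gal(L'/H)=\Gamma\times\langle\varphi\rangle$. Put $L=(L')^{\langle\varphi\rangle}$ and $H'=(L')^\Gamma$. Then $\psi$ factors through $L$. The primes above $\fp$ are totally ramified in $L/H$ and inert in $L'/L$.

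\emph{Three norm relations.} The ideal $(\sigma\fP_L)^{1-\iota}$ has trivial Artin symbol in $\Gal(L'/L)$, because $L'/F$ is abelian. By Artin reciprocity there are an ideal $\fA$ of $L'$ prime to $\ft$, and $a\in L^\times$ with $a\equiv1\bmod\ft$, such that
\[
\N_{L'/L}\fA=(a)\,(\sigma\fP_L)^{1-\iota}.
\]
Multiplying $\fA$ by an element congruent to $1$ modulo $\ft$, we make it prime to $\fp$. The elements $x=\beta_{L',S'}(\fA)$ and $y=\beta_{H',S}(\N_{L'/H'}\fA)$ are then units above $\fp$. They satisfy
\begin{equation}\label{eq:three}
\begin{gathered}
\N_{L'/H'}x=y^{1-\varphi^{-1}},\qquad \N_{L'/L}x=a^{\theta_{L,S'}},\\
\N_{H'/H}y=\bigl(\sigma\beta_{H,S}(\fP_H)\bigr)^2(\N_{L/H}a)^{\theta_{H,S}} .
\end{gathered}
\end{equation}
These follow from norm compatibility and \eqref{eq:principal}. For the second relation, note that $\Theta_{H,S'}=0$. Hence $\theta_{L,S'}$ kills the primes of $L$ above $\fp$, and $\beta_{L,S'}$ is trivial on them.

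\emph{The local computation.} Let $\mathcal L$ be the completion of $L$ at $\fP_L$. Then $L'\subset\breve{\mathcal L}$, compatibly with the two meanings of $\varphi$. By \eqref{eq:dwork}, there is a unit $\tilde y$ with $\N_\Gamma\tilde y=y$, and $x\equiv\tilde y^{1-\varphi^{-1}}i(\gamma_0)\bmod V$ for some $\gamma_0\in\Gamma$. Apply $\varphi+\dots+\varphi^k$, which kills $i(\gamma_0)$. With $Y=\tilde y^{1+\varphi+\dots+\varphi^{k-1}}$, we get
\[
Y^{\varphi-1}\equiv a^{\theta_{L,S'}}\bmod V,\qquad\N_\Gamma Y=\N_{H'/H}y .
\]
Write $z=z_{L,S'}$. Its sum over each coset $\rho\Gamma$ is zero. Hence $s_\rho=\prod_{\rho'\in\rho\Gamma}(\rho')^{z(\rho')}$ lies in $\Gamma$, and $s_{\iota\rho}=s_\rho^{-1}$. With $b=\rho^{-1}a$, the contribution of this coset to $a^{\Theta_{L,S'}}$ is
\[
\prod_{\gamma\in\Gamma}\bigl(b^{\gamma^{-1}-1}\bigr)^{z(\rho\gamma)}\equiv i(s_\rho)^{-\ord_{\rho\fP_L}(a)}\bmod V .
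\]
The part of $(a)$ above $\fp$ is $(\sigma\fP_L)^{\iota-1}$. So $a^{\Theta_{L,S'}}\equiv i(s_\sigma^2)$, and $Y^{\varphi-1}\equiv i(s_\sigma^{2^n})$. By Dwork's theorem, $\N_{H'/H}y$ has Artin symbol $s_\sigma^{-2^n}$. The factor $(\N_{L/H}a)^{\theta_{H,S}}$ in \eqref{eq:three} is a norm from $\mathcal L$, so its symbol is trivial. Applying $\psi$ gives \eqref{eq:gross}.
\end{proof}

\subsection{Units attached to test functions}
Let $\cU$ be the union of the groups $\cU_H$. Say that $G\in\cS(\A_F^\fp)$ is \emph{unramified} at a prime $\fq$ if it is the product of $1_{\cO_\fq}$ and a function of the other coordinates. If $G$ is unramified at $\ft$, put $\delta G=G-\N\ft\cdot G^{\varpi_\ft^{-1}}$.

\begin{proposition}\label{prop:alg}
Let $G\in\cS(\A_F^\fp)$ be invariant under $UZ$.
\begin{enumerate}
\item There is a unique $u(G)\in\cU\otimes\Q$ such that $\ord_\fp(\sigma_tu(G))=\sum_{j=0}^{e-1}\zeta(1_{\fp^j}\otimes G^t)$ for all $t\in(\A_F^\fp)^\times$. It is additive in $G$, and $u(G^t)=\sigma_tu(G)$.
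\item Let $G$ be unramified at $\ft$. Then $u(\delta G)^{2^{n-1}}$ is the image of a unique $\beta(G)\in\cU$ that lies in a field unramified at $\ft$ and is congruent to $1$ modulo $\ft$.
\item Let $R$ and $\psi$ be as in \S\ref{ss:I}, with $\ft\notin R$. Suppose that $\psi_\fp(F_\fp^\times)\subset\xi_\fp(F_\fp^\times)$ for a character $\xi$ unramified outside $R$. If $G$ is unramified at $\ft$ and $R$-primitive, then $2\psi_\fp(\beta(G))=2^nI_\psi(\delta G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
An element of $\cU$ with trivial valuations is a root of unity. This gives the uniqueness statements, and hence additivity and equivariance. Replacing $G$ by the sum of its translates under $U_F/U$, we may assume that $U=U_F$.

For an ideal $\fm$ prime to $\fp$, let $G_\fm$ be the characteristic function of $U_FZ\cdot(1+\fm\hat\cO_F)$, where $\hat\cO_F=\prod_{v\ne\fp}\cO_v$. Every coset of a compact open $\hat\cO_F$-submodule of $\A_F^\fp$ has the form $t^{-1}(1+\fm\hat\cO_F)$. So $G$ is a $\Z$-linear combination of functions $G_\fm^t$. In (2) and (3) we can arrange that $\ft\nmid\fm$ and $t_\ft=1$. In (3) we can also arrange that $v\mid\fm$ and $t_v\in\cO_v^\times$ for $v\in R$. It therefore suffices to treat $G=G_\fm^t$.

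Let $S$ be the set of primes dividing $\fm$, and let $\mathrm{Cl}_\fm$ be the narrow ray class group. Let $H=H_\fm$ be the class field of $\mathrm{Cl}_\fm/\langle\fp\rangle$. Let $e/e'$ be the order of $\fp$ in $\mathrm{Cl}_\fm/\langle\fp^e\rangle$. For each $j$, the map $x\mapsto\fa=(tx)\fp^{-j}$ is a bijection
\[
\{x\in F_+^\times:(1_{\fp^j}\otimes G)(x)=1\}/U_F\ \xrightarrow{\ \sim\ }\ \{\fa\subset\cO_F\text{ prime to }\fm:\ [\fa\fp^j]=[t]\text{ in }\mathrm{Cl}_\fm/\langle\fp^e\rangle\}.
\]
As $j$ runs from $0$ to $e-1$, each $\fa$ with $\sigma_\fa=\sigma_t$ on $H$ occurs $e'$ times. Thus $\sum_j\zeta(1_{\fp^j}\otimes G)=e'\zeta_S(\sigma_t|_H,0)$. On the other hand, $\ord_\fp(\sigma\beta_{H,S}(\fP_H))=2^{n-1}z_{H,S}(\sigma)$. Hence (1) and (2) hold with
\[
\beta(G)=\sigma_t\beta_{H,S}(\fP_H)^{e'},\qquad u(G)^{2^{n-1}(1-\N\ft\,\sigma_\ft^{-1})}=\beta(G).
\]
The last exponent is invertible in $\Q[\Gal(H/F)]$, and for (1) any admissible $\ft\nmid\fm$ may be used.

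For (3), the same bijections map the classes $x$ with $(1_\OO\otimes G)(x)=1$, in an $e'$-to-one manner, onto the ideals $\fa$ prime to $\fm\fp$ with $\sigma_\fa=\sigma_t$ on $H$. Artin reciprocity for $x$ gives
\[
\psi_*(x)=\psi(\sigma_t)-\psi_R(t)-\psi(\sigma_\fa).
\]
Replacing $G$ by $\delta G$ gives $\fa$ the weight $1-\N\ft\cdot1_{\ft\mid\fa}$. So the zeta values in $I_\psi(\delta G)$ are sums of the integers $e'z_{L,S'}(\rho)$ with $\rho|_H=\sigma_t$. These integers add up to zero, so the constant $\psi(\sigma_t)-\psi_R(t)$ drops out, and
\[
I_\psi(\delta G)=-e'\sum_{\rho|_H=\sigma_t}z_{L,S'}(\rho)\psi(\rho).
\]
Now apply Proposition~\ref{prop:gross}.
\end{proof}

In the setting of \S\ref{ss:values}, we have $u_{f,\tau}=u(f_c)$.

\section{Comparison of the values with Brumer--Stark units}\label{s:proof}

In this section we produce enough characters $\psi$ to deduce the main theorem from Propositions~\ref{prop:an} and~\ref{prop:alg}. Let $K$ and $H$ be as in \S\ref{ss:setup}, and define good primes and $m$ as in \S\ref{ss:values}.

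\subsection{Auxiliary primes}

\begin{lemma}\label{lem:good}
Suppose that some prime $\mathfrak l\mid\ell$ of $F$ is unramified in $H$ and has odd ramification index over $\Q$. Then $\ell$ is good for $H$.
\end{lemma}

\begin{proof}
View the inertia group of $\mathfrak l$ in $F(\mu_{\ell^\infty})/F$ as a subgroup of $\Z_\ell^\times$. Its index divides the ramification index, so it contains $-1$. Hence complex conjugation acts trivially on $H\cap F(\mu_{\ell^\infty})$.
\end{proof}

\begin{lemma}\label{lem:aux}
Let $\chi\colon F_\fp^\times\to\frac1M\Z/\Z$ be a homomorphism, and let $\gamma\in\Gal(H/F)$ be trivial on $H\cap F(\mu_M)$. Outside any given finite set there are distinct primes $\fq_1,\fq_2$ with Frobenius $\gamma$ in $H$, for which some character $\psi$ unramified outside $\{\fp,\fq_1,\fq_2\}$ has $\psi_\fp=4\chi$.
\end{lemma}

\begin{proof}
Let $E$ be the group of totally positive $\fp$-units of $F$. Identify $\mu_M$ with $\frac1M\Z/\Z$, and let $\kappa\colon\Gal(\bar F/F(\mu_M))\to\Hom(E,\mu_M)$ be the Kummer map. The image of $\Gal(\bar F/H(\mu_M))$ consists of the homomorphisms that are trivial on $E_0=E\cap H(\mu_M)^{\times M}$.

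The group $H^1(\Gal(H(\mu_M)/F),\mu_M)$ is killed by $2$, since complex conjugation is central and acts by $-1$. So each $\eta\in E_0$ satisfies $\eta^2=\alpha^M$ with $\alpha\in F^\times$, and then $\eta^4\in E^M$. Thus $4\chi$ is trivial on $E_0$. Consequently there are $\gamma_1,\gamma_2\in\Gal(\bar F/F(\mu_M))$, both restricting to $\gamma$ on $H$, with $\kappa(\gamma_2)-\kappa(\gamma_1)=4\chi|_E$.

By Chebotarev's theorem, choose $\fq_i$ with Frobenius $\gamma_i$ in $H(\mu_M,E^{1/M})$. Then $\kappa(\gamma_i)$ is the restriction to $E$ of a power residue character $\kappa_i$ of $\cO_{\fq_i}^\times$. The homomorphism $4\chi+\kappa_1-\kappa_2$ on $F_\fp^\times\times\prod_{v\ne\fp}\cO_v^\times$ is trivial on $E$. It therefore defines a character of an open subgroup of finite index in the finite ideles modulo $F_+^\times$. Let $\psi$ be any extension.
\end{proof}

\subsection{The formula}
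Let $g\in\cF^K$. By Proposition~\ref{prop:alg}, $u(g_c)\in\cU_H\otimes\Q$. Choose $\ft\nmid\fp c$, of residue characteristic greater than $n+1$, such that $g$ and $H$ are unramified at $\ft$ and $\sigma_\ft|_H=\iota$. Put $b=2^{n-1}(1+\N\ft)$. By uniqueness, $\beta(g_c)$ is fixed by $K$, so it lies in $\cU_H$. Its image in $\cU_H\otimes\Q$ is $u(g_c)^b$. Lemma~\ref{lem:sign} gives $J(\delta g)=J(g)^{1+\N\ft}$. We consider the error term
\[
\varepsilon(g)=J(\delta g)^{2^{n-1}}/\beta(g_c)=J(g)^b/\beta(g_c)\in F_\fp^\times .
\]
For ideles $t$ trivial at $\fp c\ft$, the element $\varepsilon(g^t)$ depends only on $\sigma=\sigma_t|_H$. We denote it by $\varepsilon_\sigma$.

\begin{proposition}\label{prop:key}
Let $\ell$ be a prime, and let $\gamma\in\Gal(H/F)$ be trivial on $H\cap F(\mu_{\ell^\infty})$. Then every homomorphism $\chi\colon F_\fp^\times\to\Q/\Z$ of $\ell$-power order kills the eighth power of
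\[
\varepsilon'=\prod_{j=0}^4\varepsilon_{\gamma^{-j}}^{\,(-1)^j\binom4j}.
\]
\end{proposition}

\begin{proof}
Let $M$ be the order of $\chi$. Apply Lemma~\ref{lem:aux} to $\chi$ and to $\frac1M\ord_\fp$. We get a set $R$ of four primes with Frobenius $\gamma$, not dividing $\fp c\ft$, at which $g$ is unramified. We also get characters $\psi$ and $\xi$, unramified outside $R\cup\{\fp\}$, with $\psi_\fp=4\chi$ and $\xi_\fp=\frac4M\ord_\fp$. In particular, $\xi$ is unramified at $\fp$ and $\psi_\fp(F_\fp^\times)\subset\xi_\fp(F_\fp^\times)$.

Let $g_R=g\prod_{\fq\in R}1_{\cO_\fq^\times}$. It is obtained from $g$ by applying $h\mapsto h-h^{\varpi_\fq^{-1}}$ for each $\fq\in R$. Hence $\varepsilon(g_R)=\varepsilon'$. Since $g_R$ is $R$-primitive, Propositions~\ref{prop:an} and~\ref{prop:alg} give
\[
2^n\psi_\fp(J(\delta g_R))=2^nI_\psi(\delta g_{R,c})=2\psi_\fp(\beta(g_{R,c})).
\]
Thus $8\chi(\varepsilon')=2\psi_\fp(\varepsilon(g_R))=0$.
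\end{proof}

Recall that $F_\fp^\times\simeq\Z\times\mu(F_\fp)\times\Z_p^{[F_\fp:\Q_p]}$. So an element killed by all homomorphisms of $p$-power order is a root of unity. A root of unity killed by all homomorphisms of $\ell$-power order has order prime to $\ell$.

\begin{theorem}\label{thm:general}
Let $F$ be any totally real field of degree $n$, let $\fp$ be a prime of $F$ above $p$, and let $g\in\cF^K$. If $p$ is good for $H$, then $u(g_c)\in\cU_H\otimes\Z[1/m]$ and
\[
J(g)=u(g_c)\qquad\text{in }F_\fp^\times\otimes\Z[1/m].
\]
\end{theorem}

\begin{proof}
An odd prime $\ell$ with $\mu_\ell\subset H$ is not good. So $\cU_H\otimes\Z[1/m]$ is torsion-free and embeds in $\cU_H\otimes\Q$. If $\ell\nmid m$, then $\iota$ is trivial on $H\cap F(\mu_\ell)$. We can therefore choose $\ft$ with $\N\ft\equiv1\bmod\ell$, and then $\ell\nmid b$. As $u(g_c)^b$ comes from $\cU_H$, this proves the first assertion. The quotient $\eta=J(g)/u(g_c)$ is now defined in $F_\fp^\times\otimes\Z[1/m]$, and $\eta^b=\varepsilon(g)$ for every choice of $\ft$.

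If $\ell$ is good, Proposition~\ref{prop:key} applies with $\gamma=\iota$. Since $\varepsilon_\iota=\varepsilon(g)^{-1}$, we have $\varepsilon'=\varepsilon(g)^{16}$. Thus all homomorphisms of $\ell$-power order kill $\varepsilon(g)^{128}$. Taking $\ell=p$ shows that $\varepsilon(g)$ is a root of unity, so $\eta$ has finite order. Taking $\ell\nmid m$, with $\ft$ chosen so that $\ell\nmid b$, shows that this order is prime to $\ell$. Since $m$ is inverted, $\eta=1$.
\end{proof}

Without the hypothesis on $p$, the following remains true.

\begin{proposition}\label{prop:bad}
Let $g\in\cF^K$ and $t\in(\A_F^{\fp c})^\times$. The class of $J(g^t)/\sigma_tu(g_c)$ in $F_\fp^\times\otimes\Q$ depends only on the restriction of $\sigma_t$ to $H\cap F(\mu_{p^\infty})$.
\end{proposition}

\begin{proof}
Let $\gamma$ be trivial on this field. Apply Proposition~\ref{prop:key} with $\ell=p$ to the translates of $g$. It shows that $(1-\gamma^{-1})^4$ kills the function $\sigma\mapsto\varepsilon_\sigma\in F_\fp^\times\otimes\Q$. The ring $\Q[\Gal(H/F)]$ is semisimple, so $1-\gamma^{-1}$ kills it too.
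\end{proof}

\subsection{Proofs of the results in the introduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $e$ is odd, then $p$ is good by Lemma~\ref{lem:good}; note that $e$ divides $n$. If $f(0)=0$, combine \eqref{eq:JJ} with Theorem~\ref{thm:general}. In general, choose $t\in(\A_F^{\fp c})^\times$ with $\sigma_t|_H=\iota$, and apply Theorem~\ref{thm:general} to $g=f-f^t$. We have $u(g_c)=u_{f,\tau}^2$, and $J(g)=\cJ_f[\tau]^2$ modulo $p^\Z$ by Lemma~\ref{lem:sign}. The result follows because $m$ is even.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:RX}]
Here $f=1$, $\Lambda=\fa^{-1}$ and $U=U_F$, and $H$ is the narrow Hilbert class field. Formula \eqref{eq:defu} reads $\ord_\fp(\sigma u_{1,\tau})=(1-c^n)\zeta(\sigma\sigma_\fa,0)$. This characterizes $u^{\sigma_\fa}$ by \cite[Proposition 6.2]{RX}. The claim about $m$ is Lemma~\ref{lem:good}. Taking logarithms and using Proposition~\ref{prop:compare} gives $J_{E,\mathcal L}[\tau]=\log_p(u^{\sigma_\fa})$. After division by $1-c^n$, both sides are independent of $c$ \cite[Proposition 5.8]{RX}. So the conjecture also holds for the smoothing integers excluded here.
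\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CFT}]
Let $L$ be such a CM field. Let $\fm$ be its conductor, and let $\chi$ be a faithful complex character of $\Gal(L/F)$, which is totally odd. Choose $c$ prime to $\fm$. Let $G=\sum_tG_\fm^t$, where the ideles $t$ are trivial at $pc$, have integral inverses, and have symbols that enumerate $\Gal(H_\fm/L)$. By the proof of Proposition~\ref{prop:alg}, $u(G)\in\cU_L\otimes\Q$ and
\[
\sum_{\sigma\in\Gal(L/F)}\chi(\sigma)\ord_\fp(\sigma u(G))=L(\chi,0)\neq0 .
\]
Write $G=g\otimes1_{\Lambda_c}$, and choose $\fq\nmid pc\fm$ with $\sigma_\fq|_L=\iota$. Then $f=g-g^{\varpi_\fq^{-1}}$ is a level function with $f(0)=0$, and $u_{f,\tau}=u(G)^{2(\sigma_{(c)}-c^n)}$. This element still has a nonzero component at a faithful character, so its stabilizer in $\Gal(L/F)$ is trivial. By Theorem~\ref{thm:main}, every sufficiently divisible power of $\cJ_f[\tau]$ lies in $L$ and generates it.

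Now let $p\ne p'$ be inert, and let $\psi$ be any character of $\Gal(F^{\mathrm{ab}}/F)$. After adding characters of the fields $F(\sqrt{\alpha_i})$, we may assume that $\psi$ is totally even. Finitely many local characters of finite order always extend to a global one \cite[Chapter X, Theorem 5]{AT}. So there is a totally odd $\psi_1$ whose component at $p$ is trivial and whose component at $p'$ is that of $\psi$. Then $\psi_1$ cuts out a cyclic CM extension split at $p$, and $\psi-\psi_1$ cuts out one split at $p'$.
\end{proof}

\end{document}
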